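\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\dn}[1]{\lVert #1\rVert_{*}}

\begin{document}

\title[Palette sparsification for Vizing's theorem]
{Palette sparsification for Vizing's theorem: Lists of polylogarithmic size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $C$ with the following property. If $G$ is an $n$-vertex graph of maximum degree $\Delta$, and each edge independently receives a random list of at least $\log^C n$ colours from $\{1,\dots,\Delta+1\}$, then with high probability $G$ has a proper edge-colouring from these lists. Earlier results of this kind either use $(1+o(1))\Delta$ colours or concern complete graphs and nearly complete bipartite graphs. The palette cannot be reduced to $\Delta$ colours, even for bipartite graphs, and the list size is best possible up to the value of $C$. The proof constructs a spread distribution on the $(\Delta+1)$-edge-colourings of an arbitrary graph, which also shows that there are at least $(\Delta/\log^C n)^{e(G)}$ such colourings.
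\end{abstract}

\maketitle

\section{Introduction}

A \emph{proper $N$-edge-colouring} of a graph $G$ assigns a colour from $[N]=\{1,\dots,N\}$ to each edge so that every colour class is a matching. Vizing's theorem~\cite{Viz} states that every simple graph of maximum degree $\Delta$ has a proper $(\Delta+1)$-edge-colouring, and K\H{o}nig's theorem states that $\Delta$ colours suffice for bipartite graphs. The usual proofs exchange colours along alternating paths, and so they need every colour to be available at every edge.

In this paper, we show that Vizing's theorem remains true when each edge may use only polylogarithmically many randomly chosen colours (see Theorem~\ref{thm:main}).

\subsection{Palette sparsification}

In a \emph{random $(k,N)$-list assignment} $\cL$, the edges $e$ of $G$ receive independent, uniformly random $k$-sets $\cL(e)\subseteq[N]$. In a \emph{random $(p,N)$-list assignment}, each colour belongs to each list independently with probability $p$. An \emph{$\cL$-edge-colouring} is a proper edge-colouring in which every edge takes a colour from its own list.

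For vertex colouring, the palette sparsification theorem of Assadi, Chen, and Khanna~\cite{ACK} says that random lists of size $O(\log n)$ from $[\Delta+1]$ suffice for every $n$-vertex graph of maximum degree $\Delta$. Kahn and Kenney~\cite{KK} found the optimal constant; see~\cite{AA,AK,CE} for other proofs and variants. Applied to line graphs, these results give edge-colourings with $2\Delta-1$ colours. The form of Kahn's list edge-colouring theorem~\cite{KahnList} in which degrees are counted separately for each colour gives $(1+\eps)\Delta$ colours with lists of size $O_\eps(\log n)$.

It is natural to ask whether short random lists suffice for Vizing's palette $[\Delta+1]$. This is difficult already for complete graphs, where it is a threshold problem for designs. The corresponding problem for $K_{n,n}$ was posed by Casselgren and H\"aggkvist~\cite{CH}, among others. After work of Sah, Sawhney, and Simkin~\cite{SSS}, Kang, Kelly, K\"uhn, Methuku, and Osthus~\cite{KKKMO} showed that lists of size $O(\log^2n)$ from an optimal palette suffice for complete graphs and for nearly complete regular bipartite graphs. Keevash~\cite{Kee} and Jain and Pham~\cite{JP} improved this to $O(\log n)$.

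\subsubsection{Main result}

We answer the question for all graphs, with lists of polylogarithmic size.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all sufficiently large $n$. Let $G$ be an $n$-vertex graph of maximum degree $\Delta$. Let $\cL$ be a random $(k,\Delta+1)$-list assignment with $\log^Cn\le k\le\Delta+1$, or a random $(p,\Delta+1)$-list assignment with $\log^Cn/\Delta\le p\le1$. Then $G$ has an $\cL$-edge-colouring with probability at least $1-1/n$.
\end{theorem}

We know of no earlier result with $\Delta+1$ colours and lists of size $o(\Delta)$ which covers all graphs, or even all bipartite graphs.

Lists of logarithmic size are necessary. Indeed, if $G$ is a star with $n-1$ edges, then all but one of the colours must occur in some list, which requires $k\ge(1-o(1))\log n$. We do not determine the optimal exponent: our proof gives $C=605$, and we have not tried to reduce this.

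The palette is best possible even when $G$ is $\Delta$-edge-colourable. Take $\Delta$ copies of $K_{\Delta,\Delta}$, delete an edge $x_iy_i$ from the $i$th copy, and add the edges $y_ix_{i+1}$ cyclically. The resulting graph is $\Delta$-regular and bipartite, and each of its perfect matchings contains all of the added edges or none of them. So these $\Delta$ edges share a colour in every proper $\Delta$-edge-colouring. A random $(1/2,\Delta)$-list assignment permits this with probability at most $\Delta2^{-\Delta}$.

\subsection{Spreadness}

We deduce Theorem~\ref{thm:main} from the existence of a suitable random colouring.

\begin{definition}[Spreadness]
A random map $\varphi$ defined on a finite set $E$ is \emph{$q$-spread} if $\PP(\varphi|_T=\psi)\le q^{|T|}$ for every $T\subseteq E$ and every map $\psi$ defined on $T$. A random subset $R$ of $E$ is \emph{$q$-spread} if $\PP(T\subseteq R)\le q^{|T|}$ for every $T\subseteq E$.
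\end{definition}

\begin{theorem}[Frankston, Kahn, Narayanan, and Park~\cite{FKNP}]\label{thm:FKNP}
There is a constant $K$ such that the following holds. Let $\ell\ge2$, and let $\mathcal H$ be a family of subsets of a finite set $X$, each of size at most $\ell$, which supports a $q$-spread random set. If each element of $X$ is kept independently with probability $p\ge Kq\log\ell$, then with probability at least $1/2$ the kept elements include a member of $\mathcal H$.
\end{theorem}

\begin{theorem}\label{thm:spread}
For sufficiently large $n$, every $n$-vertex graph of maximum degree $\Delta\ge1$ has a $(\log^{601}n/\Delta)$-spread random proper $(\Delta+1)$-edge-colouring.
\end{theorem}

To deduce Theorem~\ref{thm:main}, regard colourings as subsets of $E(G)\times[\Delta+1]$ and apply Theorem~\ref{thm:FKNP} with $\ell=n^2$. Taking the union of $\lceil3\log n\rceil$ independent trials shows that $p=\log^{604}n/\Delta$ gives failure probability at most $n^{-2}$. For this $p$, all lists have size at most $\log^{605}n$ with probability at least $1-n^{-2}$. The statement for lists of fixed size follows, since both kinds of list can be taken to be initial segments of one random ordering of the colours at each edge.

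Taking $T=E(G)$ in the definition of spreadness gives a counting version of Vizing's theorem.

\begin{corollary}
For sufficiently large $n$, every $n$-vertex graph $G$ of maximum degree $\Delta\ge1$ has at least $(\Delta/\log^{601}n)^{e(G)}$ proper $(\Delta+1)$-edge-colourings.
\end{corollary}

\subsection{Reductions}

Let $n$ be large, let $\eps:=2/\log n$, and let $G$ be a $\Delta$-regular graph on at most $n$ vertices, where $\Delta\ge\log^{600}n$. Write $N:=\Delta+1$. A \emph{near-clique} is a set $S\subseteq V(G)$ of odd size at least $3$ such that
\[
 |S|+e(S,V(G)\setminus S)<(1+\eps)N.
\]
If $3\le|S|\le\Delta$, then the left side is at least $|S|(\Delta+2-|S|)\ge2\Delta$. Hence every near-clique satisfies
\begin{equation}\label{eq:nc}
 N\le|S|<(1+\eps)N\qquad\text{and}\qquad e(S,V(G)\setminus S)<\eps N.
\end{equation}
In particular, each vertex of $S$ is adjacent to all but at most $2\eps N$ of the other vertices of $S$.

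Distinct near-cliques are disjoint. Indeed, if $S$ and $S'$ share a vertex, then they share at least $\Delta-2\eps N$ of its neighbours. A vertex of $S\setminus S'$ would then send more than $\eps N$ edges to $S'$. So $S\subseteq S'$, and $S=S'$ by symmetry.

The next two results are stated for $n$, $\Delta$ and $G$ as above.

\begin{theorem}[Graphs without near-cliques]\label{thm:free}
If $G$ has no near-clique, then it has a $(\log^{401}n/\Delta)$-spread random proper $(\Delta+1)$-edge-colouring.
\end{theorem}

\begin{theorem}[Near-clique extension]\label{thm:extend}
Let $S$ be a near-clique of $G$, and let $\varphi$ be a proper $(\Delta+1)$-edge-colouring of the edges leaving $S$. Then there is a $(\log^{34}n/\Delta)$-spread random $(\Delta+1)$-edge-colouring of $G[S]$ whose union with $\varphi$ is always proper.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
First let $G$ be as above. Call an edge \emph{inner} if it lies inside a near-clique. Define a $\Delta$-regular graph $G^*$ on $V(G)\times\{0,1\}$ as follows. An inner edge $vw$ gives the two edges $(v,i)(w,1-i)$, and any other edge $vw$ gives the two edges $(v,i)(w,i)$. Assume that $G^*$ also has at most $n$ vertices.

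We claim that $G^*$ has no near-clique. A triangle of $G$ has $0$, $1$ or $3$ inner edges, whereas a triangle of $G^*$ changes layer an even number of times. So no edge between the layers lies in a triangle. A near-clique $T$ of $G^*$ induces a connected graph with every edge in a triangle, and hence lies in one layer. By~\eqref{eq:nc}, a copy of a vertex from a near-clique of $G$ has fewer than $\eps N$ neighbours in its own layer, so it is not in $T$. The projection of $T$ is therefore a near-clique of $G$ which is disjoint from every near-clique of $G$, a contradiction.

Apply Theorem~\ref{thm:free} to $G^*$ and restrict to one layer. This colours all edges of $G$ that are not inner. Given this colouring, apply Theorem~\ref{thm:extend} independently to each near-clique. Multiplying the conditional probabilities shows that the resulting colouring of $G$ is $(\log^{401}n/\Delta)$-spread.

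Now let $G$ be any $n$-vertex graph of maximum degree $\Delta$. If $\Delta\le\log^{601}n$, then any colouring given by Vizing's theorem will do. Otherwise, take $2\Delta$ copies of $G$ and place a $(\Delta-d(v))$-regular graph on the copies of each vertex $v$. This gives a $\Delta$-regular supergraph on at most $2n^2$ vertices. Apply the above with $4n^2$ in place of $n$, and restrict the colouring to $G$.
\end{proof}

\subsection{Open problems}

For complete graphs, the results of~\cite{JP,Kee} give the optimal order of the list size. It remains open whether this can be achieved in general.

\begin{problem}
Does every graph of maximum degree $\Delta$ have an $O(1/\Delta)$-spread random proper $(\Delta+1)$-edge-colouring?
\end{problem}

A positive answer would give lists of size $O(\log n)$. It would already be interesting to replace $\log n$ by $\log\Delta$ in Theorem~\ref{thm:spread}.

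\subsection{Outline of the paper}

It remains to prove Theorems~\ref{thm:free} and~\ref{thm:extend}. Section~\ref{sec:overview} describes the ideas and their origins, and Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:vortex} proves a decomposition lemma which is used for both theorems. We prove Theorem~\ref{thm:free} in Section~\ref{sec:free} and Theorem~\ref{thm:extend} in Section~\ref{sec:extend}.

\section{Overview of the proofs}\label{sec:overview}

\subsection{The edge vortex}

Our source of spreadness is the \emph{edge vortex} of Kang, Kelly, K\"uhn, Methuku, and Osthus~\cite{KKKMO}. The edges are divided at random into sparse pieces, which are arranged in levels of geometrically decreasing size. The edges left uncoloured by one level are distributed at random among the pieces of the next level, and must be coloured there. Thus each edge is coloured in one of two random pieces. This makes the colouring spread, however the individual pieces are coloured. We also take from~\cite{KKKMO} the observation that degree errors do not accumulate, because everything removed so far is regular.

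In~\cite{KKKMO} the pieces are bipartite expanders. Expansion gives a regular subgraph containing the leftover, and K\H{o}nig's theorem colours it. Our pieces need not be bipartite or expanding, so we need a different way to cover the leftover.

\subsection{Using the extra colour}

Attach a half-edge to each vertex of a $\Delta$-regular graph, to record the colour missing there. A proper $(\Delta+1)$-edge-colouring becomes a decomposition into perfect matchings. If the half-edges are regarded as connections to the ground in an electrical network, then every edge has effective resistance $O(1/\Delta)$, whatever the graph. As in the work of Spielman and Srivastava~\cite{SS}, a random subgraph of polylogarithmic degree then approximates the Laplacian, and the same holds for the signless Laplacian. This replaces expansion. (For the relation between sparsification and perfect matchings in regular bipartite graphs, and the obstacles that arise without half-edges, see~\cite{GKK,GLS}.)

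The signless Laplacian lets us correct degree errors, and the Laplacian controls the odd cuts. If there are no near-cliques, then the odd-cut constraints in Edmonds' matching polytope hold with room to spare. We can therefore remove random perfect matchings from a piece, one at a time, until the leftover is covered and the piece is almost exhausted. Sampling colour classes from the matching polytope is an idea used by Kahn~\cite{KahnMulti} for multigraphs.

\subsection{The last piece}

The vortex leaves a regular graph $F$ of polylogarithmic degree. For Theorem~\ref{thm:free}, we reserve in advance a sparse bipartite graph and a small proportion of the half-edges. We cover $F$ by perfect matchings using this reserve, and colour the rest of the reserve by K\H{o}nig's theorem. Bipartite remainders are used in this way in~\cite{FJS,KKKMO}.

In a near-clique there may be no half-edges to spare. For Theorem~\ref{thm:extend}, we instead reduce to a nearly complete regular graph of even order. There $F$ is a good expander, and a theorem of Ferber and Jain~\cite{FJ} colours it.

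\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Basic terminology}

From now on, $n$ is sufficiently large, $\lambda:=\log n$ is its natural logarithm, and every graph has at most $n$ vertices. All implicit constants are absolute. We write $a=b\pm c$ if $|a-b|\le c$. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $e^{-\Omega(\lambda^2)}$. We take intersections of polynomially many such events without comment.

A \emph{graph with half-edges} $\Gamma=(V,E)$ consists of a set $E$ of subsets of $V$ of size one or two. We call all of these \emph{edges}, those of size one \emph{half-edges}, and those of size two \emph{ordinary}. The degree of a vertex is the number of edges containing it. A \emph{matching} is a set of disjoint edges, and it is \emph{perfect} if it covers $V$. For $S\subseteq V$, let $\delta(S)$ be the set of edges with exactly one vertex in $S$. This includes the half-edges at vertices of $S$. We write $\delta(v)$ for $\delta(\{v\})$.

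We identify a set of edges with its indicator vector in $\RR^E$. For a function $y$ and a set $T$, we write $y(T):=\sum_{t\in T}y(t)$.

\subsection{Tools}

\begin{lemma}[Matrix Bernstein and Azuma inequalities, see Tropp~\cite{Tro}]\label{lem:matrix}
Let $X_1,\dots,X_m$ be random real symmetric matrices of order $\nu$, and let $t>0$.
\begin{enumerate}[label=(\roman*)]
\item If the $X_i$ are independent, $\EE X_i=0$, $\nm{X_i}\le c$ and $\nm{\sum_i\EE X_i^2}\le s$, then
\[ \PP\big(\nm{\textstyle\sum_iX_i}\ge t\big)\le2\nu\exp\big(-t^2/(2s+2ct/3)\big).\]
\item If the $X_i$ are martingale differences and $\nm{X_i}\le c_i$ for constants $c_i$, then
\[ \PP\big(\nm{\textstyle\sum_iX_i}\ge t\big)\le2\nu\exp\big(-t^2/(8\textstyle\sum_ic_i^2)\big).\]
\end{enumerate}
\end{lemma}

In particular, if $\mu\ge\lambda^2$, then a sum of independent indicators with mean at most $\mu$ is w.v.h.p.\ within $\lambda\sqrt\mu$ of its mean. We refer to this as Chernoff's bound.

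\begin{theorem}[Edmonds~\cite{Edm}]\label{thm:edmonds}
Let $(V,E)$ be a graph with half-edges, and let $x\in\RR_{\ge0}^E$. Suppose that $x(\delta(v))=1$ for all $v\in V$, and $x(\delta(S))\ge1$ for all $S\subseteq V$ of odd size. Then there is a random perfect matching $M$ with $\EE M=x$.
\end{theorem}

To obtain this form, note that the ordinary edges inside an odd set $S$ have weight at most $(|S|-1)/2$. So the restriction of $x$ to the ordinary edges lies in the matching polytope. The corresponding random matching misses $v$ with probability $x(\{v\})$, and never misses a vertex without a half-edge.

\begin{theorem}[Ferber and Jain~\cite{FJ}]\label{thm:FJ}
For every $\gamma>0$, the following holds for sufficiently large $d$. If a $d$-regular graph has even order, and all adjacency eigenvalues other than the largest have absolute value less than $d^{1-\gamma}$, then it has a proper $d$-edge-colouring.
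\end{theorem}

\begin{theorem}[Krivelevich, Lee, and Sudakov~\cite{KLS}]\label{thm:KLS}
There is a constant $K$ such that the following holds. If the edges of a $\nu$-vertex graph of minimum degree at least $\nu/2$ are kept independently with probability $p\ge K\log\nu/\nu$, then the resulting graph is Hamiltonian with probability tending to $1$ as $\nu\to\infty$.
\end{theorem}

We also need a degree condition for factors of bipartite graphs.

\begin{lemma}\label{lem:factor}
Let $B$ be a bipartite graph, let $0\le a\le b$ be integer-valued functions on $V(B)$, and let $\tau>0$. Suppose that every vertex $v$ satisfies $b(v)^2\le\tau$ and
\[ a(N_B(v))\le\tau\le b(N_B(v)). \]
Then $B$ has a spanning subgraph $B'$ with $a(v)\le d_{B'}(v)\le b(v)$ for all $v$.
\end{lemma}

\begin{proof}
By Hoffman's circulation theorem (see~\cite{FF}), such a subgraph exists if and only if
\[ a(S)\le b(T)+e(S,W\setminus T)\qquad\text{for all }S\subseteq U,\ T\subseteq W, \]
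for both orderings $(U,W)$ of the two sides. For an edge $vw$ with $v\in U$ and $w\in W$, put $y(vw):=a(v)b(w)/b(N_B(v))\le1$. The total weight at $v\in U$ is $a(v)$. The total weight at $w\in W$ is at most $b(w)a(N_B(w))/\tau\le b(w)$. The inequality follows by summing $y$ over the edges meeting $S$.
\end{proof}

\section{Spread approximate decompositions}\label{sec:vortex}

Let $\Gamma=(V,E)$ be an $N$-regular graph with half-edges, and let $u\in\RR^E$ have all coordinates equal to $1/N$. Define $\beta_e^\pm\in\RR^V$ by $\beta_e^\pm:=\mathbf 1_v\pm\mathbf 1_w$ if $e=\{v,w\}$, with the ends in an arbitrary order, and by $\beta_e^\pm:=\mathbf 1_v$ if $e=\{v\}$. For $y\in\RR^E$ and $g\in\RR^V$, let
\[ Q_\pm(y,g):=\sum_{e\in E}y(e)\langle\beta_e^\pm,g\rangle^2 .\]
Note that $\langle\beta_e^+,g\rangle=g(e)$ and $Q_-(y,\mathbf 1_S)=y(\delta(S))$. We use two seminorms on $\RR^E$.
\begin{itemize}
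\item $\nm y$ is the least $t\ge0$ such that $|Q_\pm(y,g)|\le tQ_\pm(u,g)$ for both signs and all $g\in\RR^V$.
\item $\dn y$ is the least $t\ge0$ such that $|\sum_ey(e)g(e)|\le tQ_+(u,g)$ for all $g\in\{-1,0,1\}^V$.
\end{itemize}
The second depends only on the degrees $y(\delta(v))$, since $\sum_ey(e)g(e)=\sum_vg(v)y(\delta(v))$. The following facts are immediate from the definitions and the inequality $|j|\le j^2$ for integers $j$.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} If $|y(e)|\le z(e)$ for all $e$, then $\nm y\le\nm z$ and $\dn y\le\nm z$.
\item\label{N2} We have $\nm u=\dn u=1$, and $|y(\delta(S))|\le\nm y\,|\delta(S)|/N$ for all $y$ and $S$.
\item\label{N3} Every perfect matching $M$ satisfies $\dn{M-u}=0$.
\end{enumerate}

\begin{definition}[Robust graph]
We say that $\Gamma$ is \emph{robust} if
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} for every $S\subseteq V$ of odd size, either $|\delta(S)|\ge(1+1/\lambda)N$ or $\delta(S)=\delta(v)$ for some vertex $v$, and
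\item\label{R2} $\langle\beta_e^\pm,g\rangle^2\le20\,Q_\pm(u,g)$ for both signs, all $e\in E$ and all $g\in\RR^V$.
\end{enumerate}
\end{definition}

The aim of this section is the following lemma.

\begin{lemma}[Decomposition lemma]\label{lem:decomp}
Let $\Gamma$ be robust and $N$-regular, with $N\ge\lambda^{40}$. Then there are an integer $d\in[\lambda^{31},\lambda^{33}]$ and a random decomposition of $E$ into perfect matchings $M_1,\dots,M_{N-d}$ and a $d$-regular graph $F$ such that
\begin{enumerate}[label=(\roman*)]
\item $\nm{F-du}\le d/\lambda$ always holds, and
\item the map which takes the value $i$ on $M_i$ and the value $0$ on $F$ is $(\lambda^{33}/N)$-spread.
\end{enumerate}
\end{lemma}

For the rest of the section, fix such a graph $\Gamma$.

\subsection{Random subgraphs and random matchings}

\begin{lemma}\label{lem:sample}
Let $p\in[0,1]^E$ and $\mu\ge\max\{\nm p,\lambda^2\}$. If $J$ contains each edge $e$ independently with probability $p(e)$, then w.v.h.p.\ $\nm{J-p}\le\lambda\sqrt\mu$ and $\dn{J-p}\le\lambda\sqrt\mu$.
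\end{lemma}

\begin{proof}
Fix a sign and omit it from the notation. Let $A:=\sum_eu(e)\beta_e\beta_e^{\mathsf T}$, let $A^\dagger$ be its pseudoinverse, and let $\gamma_e:=(A^\dagger)^{1/2}\beta_e$. Every $\beta_e$ lies in the range of $A$. So the least $t$ with $|Q(y,\cdot)|\le tQ(u,\cdot)$ is the operator norm of $\sum_ey(e)\gamma_e\gamma_e^{\mathsf T}$, and~\ref{R2} says that $\langle\gamma_e,\gamma_e\rangle\le20$.

Let $z:=J-p$. The matrices $z(e)\gamma_e\gamma_e^{\mathsf T}$ are independent, have mean zero, and have norm at most $20$. The sum of their expected squares is at most $20\sum_ep(e)\gamma_e\gamma_e^{\mathsf T}$, which has norm at most $20\mu$. Since $\lambda\sqrt\mu\le\mu$, Lemma~\ref{lem:matrix}(i) gives the first bound.

For the second bound, take the plus sign. For $e\in E$, let $\phi_e:=\sum_{e'}z(e')\langle\gamma_e,\gamma_{e'}\rangle$. The summands are independent, have mean zero, and are at most $20$ in absolute value. Their total variance is at most
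\[ \sum_{e'}p(e')\langle\gamma_e,\gamma_{e'}\rangle^2\le\mu\langle\gamma_e,\gamma_e\rangle\le20\mu. \]
So w.v.h.p.\ $|\phi_e|\le\lambda\sqrt\mu$ for all $e$. The vector $w:=\sum_ez(e)\beta_e$ satisfies $w=AA^\dagger w=\sum_eu(e)\phi_e\beta_e$. Hence every $g\in\{-1,0,1\}^V$ satisfies
\[ \Big|\sum_ez(e)g(e)\Big|=|\langle w,g\rangle|\le\lambda\sqrt\mu\sum_eu(e)|g(e)|\le\lambda\sqrt\mu\,Q_+(u,g).\qedhere \]
\end{proof}

Next we move a vector that is close to $u$ into the perfect matching polytope. It is important that the size of the correction depends only on the second seminorm.

\begin{lemma}\label{lem:correct}
Let $y\in\RR^E_{\ge0}$ satisfy $\nm{y-u}\le1/(20\lambda)$ and $\dn{y-u}\le\eta\le1/(20\lambda)$. Then there is a random perfect matching $M$ with $\PP(e\in M)=(1\pm4\eta)y(e)$ for all $e$.
\end{lemma}

\begin{proof}
We claim that every $g\in\RR^V$ satisfies
\begin{equation}\label{eq:dual}
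 \sum_vg(v)\big(1-y(\delta(v))\big)\le4\eta\sum_ey(e)|g(e)|.
\end{equation}
If $g\in\{-1,0,1\}^V$, then the left side is at most $\eta Q_+(u,g)\le2\eta Q_+(y,g)$, and~\eqref{eq:dual} follows from $|g(e)|\le2$. For general $g$, let $g_t(v)$ be the sign of $g(v)$ if $|g(v)|>t$, and $0$ otherwise. Then $g=\int_0^\infty g_t\,dt$, and $|g(e)|=\int_0^\infty|g_t(e)|\,dt$ for every edge $e$. Integrating over $t$ proves the claim.

The right side of~\eqref{eq:dual} is the support function of the compact convex set
\[ \big\{(z(\delta(v)))_{v\in V}:\ |z(e)|\le4\eta y(e)\text{ for all }e\big\}. \]
By the separation theorem, this set contains $(1-y(\delta(v)))_{v\in V}$. So there is a vector $x$ with $x(e)=(1\pm4\eta)y(e)$ for all $e$ and $x(\delta(v))=1$ for all $v$. If $|\delta(S)|\ge(1+1/\lambda)N$, then~\ref{N2} gives
\[ x(\delta(S))\ge(1-4\eta)\Big(1-\frac1{20\lambda}\Big)\Big(1+\frac1\lambda\Big)\ge1. \]
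By~\ref{R1}, we may apply Theorem~\ref{thm:edmonds} to $x$.
\end{proof}

A matching given by Lemma~\ref{lem:correct} could use up a whole cut. We prevent this by choosing it inside a sparse random subgraph.

\begin{lemma}\label{lem:thin}
Let $y\in\RR^E_{\ge0}$ have all its non-zero coordinates in $[1/n,\lambda^{-6}]$. Suppose that $\nm{y-u}\le1/(30\lambda)$ and $\dn{y-u}\le\lambda^{-2}$. Then there is a random perfect matching $M$ such that $\nm M\le2\lambda^6$ always holds, and $\PP(e\in M)=(1\pm11\lambda^{-2})y(e)$ for all $e$.
\end{lemma}

\begin{proof}
Let $J$ contain each edge $e$ independently with probability $\lambda^6y(e)$. By Lemma~\ref{lem:sample} with $\mu=2\lambda^6$, w.v.h.p.
\[ \nm{\lambda^{-6}J-u}\le1/(20\lambda)\qquad\text{and}\qquad\dn{\lambda^{-6}J-u}\le\tfrac52\lambda^{-2}. \]
Condition on this event. As the non-zero coordinates of $y$ are at least $1/n$, we still have $\PP(e\in J)=(1\pm\lambda^{-3})\lambda^6y(e)$. Given $J$, choose $M$ by applying Lemma~\ref{lem:correct} to $\lambda^{-6}J$. Then $M$ has the stated marginals. Moreover, $M\subseteq J$, so $\nm M\le\nm J\le2\lambda^6$.
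\end{proof}

\subsection{Covering down}

Let $f:=\lambda^{20}$, and choose an integer $\ell\ge2$ such that
\[ D:=N/(2^\ell-1)\in[\lambda^{32},3\lambda^{32}]. \]
We call $H\subseteq E$ \emph{quasirandom} if both $\nm{H-Du}$ and $\dn{H-Du}$ are at most $\lambda\sqrt D$. Note that $\lambda\sqrt D\le2\lambda^{17}$.

\begin{lemma}[Cover down lemma]\label{lem:cover}
Let $H\subseteq E$ be quasirandom, and let $L\subseteq E\setminus H$ and $h\in\RR$ satisfy
\[ \nm L\le f\qquad\text{and}\qquad\dn{H+L-hu}\le4\lambda\sqrt D. \]
Then $H\cup L$ can be decomposed into $\lfloor h-f/20\rfloor$ perfect matchings and a set $L'\subseteq H$ with $\nm{L'}\le f/10$.
\end{lemma}

\begin{proof}
By~\ref{N1} and~\ref{N2}, we have $|h-D|=\dn{(h-D)u}\le5\lambda\sqrt D+f\le2f$.

\smallskip\noindent\textbf{Step 1.} \emph{Covering $L$.}

We remove $t_1:=\lceil24\lambda^3f\rceil$ perfect matchings in turn, each of norm at most $2\lambda^6$. Suppose that $\tilde H\subseteq H$ and $\tilde L\subseteq L$ are the edges not yet removed, and let
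\[ y:=\frac{\tilde H}{D}+\frac{\tilde L}{4\lambda^2f}. \]
By~\ref{N1}, both $\nm{y-u}$ and $\dn{y-u}$ are at most
\[ \frac{\lambda\sqrt D+2\lambda^6t_1}{D}+\frac1{4\lambda^2}\le\lambda^{-2}. \]
So we may choose the next matching by Lemma~\ref{lem:thin}. It lies in $\tilde H\cup\tilde L$, and it contains any given edge of $\tilde L$ with probability at least $1/(8\lambda^2f)$. An edge of $L$ therefore survives all $t_1$ steps with probability at most $e^{-3\lambda}=n^{-3}$. Fix an outcome in which no edge of $L$ survives, and let $H_0\subseteq H$ be what remains.

\smallskip\noindent\textbf{Step 2.} \emph{Covering most of $H_0$.}

Let $t_2:=\lfloor h-f/20\rfloor-t_1$. For $0\le t\le t_2$, let $d_t:=h-t_1-t$, so that $f/20\le d_t\le2D$. We will choose perfect matchings $P_t\subseteq H_t$, and we put $H_{t+1}:=H_t\setminus P_t$ and $y_t:=H_t/d_t$. Since only perfect matchings have been removed from $H\cup L$, \ref{N3} gives
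\[ \dn{y_t-u}\le4\lambda\sqrt D/d_t\le\lambda^{-2} \]
for every $t$. Moreover,
\[ \nm{y_0-u}\le\big(\lambda\sqrt D+2\lambda^6t_1+|D-d_0|\big)/d_0\le\lambda^{-2}. \]
As long as $t<t_2$ and $\nm{y_t-u}\le1/(30\lambda)$, choose $P_t$ by applying Lemma~\ref{lem:thin} to $y_t$. If the latter inequality fails, stop, and take all later increments below to be zero.

Let $x_t$ be the conditional expectation of $P_t$ given the earlier choices. Then
\begin{equation}\label{eq:increment}
 y_{t+1}-y_t=\frac{y_t-P_t}{d_{t+1}}=\frac{y_t-x_t}{d_{t+1}}+\frac{x_t-P_t}{d_{t+1}}.
\end{equation}
By~\ref{N1}, we have $\nm{y_t-x_t}\le11\lambda^{-2}\nm{y_t}\le22\lambda^{-2}$. Also $\sum_t1/d_{t+1}=O(\log\lambda)$. So the first terms on the right of~\eqref{eq:increment} have total norm $O(\lambda^{-2}\log\lambda)$.

The second terms are martingale differences of norm at most $c_t:=3\lambda^6/d_{t+1}$, and $\sum_tc_t^2=O(\lambda^{12}/f)=O(\lambda^{-8})$. Represent $\nm\cdot$ by operator norms as in the proof of Lemma~\ref{lem:sample}. By Lemma~\ref{lem:matrix}(ii), w.v.h.p.\ all partial sums of these terms have norm at most $\lambda^{-2}$.

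In this event, $\nm{y_t-u}=O(\lambda^{-2}\log\lambda)<1/(30\lambda)$ throughout, so the process runs for all $t_2$ steps. Since $d_{t_2}<f/20+1$, the set $L':=H_{t_2}$ satisfies $\nm{L'}=d_{t_2}\nm{y_{t_2}}\le f/10$.
\end{proof}

\subsection{The proof}

We now apply Lemma~\ref{lem:cover} along an edge vortex, following the scheme of~\cite{KKKMO}.

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $I_1,\dots,I_\ell$ be disjoint index sets with $|I_i|=2^{\ell-i}$, and let $I$ be their union. Independently for each edge $e$, choose $X_e\in I$ uniformly at random. If $X_e\in I_i$ with $i<\ell$, also choose $Y_e\in I_{i+1}$ uniformly at random; otherwise let $Y_e:=X_e$. For every $j\in I$,
\begin{equation}\label{eq:two}
 \PP\big(j\in\{X_e,Y_e\}\big)\le3/|I|=3D/N.
\end{equation}
Let $H_j:=\{e:X_e=j\}$. By Lemma~\ref{lem:sample}, w.v.h.p.\ every $H_j$ is quasirandom.

We treat the levels $i=1,\dots,\ell-1$ in order. For each $j\in I_i$, we apply Lemma~\ref{lem:cover} to $H_j$, a set $L_j$, and a number $h_i$ which does not depend on the random choices. We select its outcome by a fixed rule. For the first level, take $L_j:=\varnothing$ and $h_1:=D$.

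Suppose that level $i$ has been treated. The number of perfect matchings removed so far is the non-random number $s_i:=\sum_{i'\le i}|I_{i'}|\lfloor h_{i'}-f/20\rfloor$. Let $m:=|I_{i+1}|$, and let $K_i$ be the union of the $2m$ sets $L'$ produced at level $i$. Then $\nm{K_i}\le mf/5$. The set $E$ is the disjoint union of $K_i$, the $s_i$ perfect matchings, and the $2m-1$ sets $H_j$ in later levels. Since $E=Nu$ as a vector, \ref{N3} gives
\begin{equation}\label{eq:leftover}
 \dn{K_i-c_iu}\le2m\lambda\sqrt D,\qquad\text{where }c_i:=N-s_i-(2m-1)D.
\end{equation}
For $j\in I_{i+1}$, let $L_j:=\{e\in K_i:Y_e=j\}$. Every $e\in K_i$ has $X_e\in I_i$, so $Y_e$ has not yet been exposed. By Lemma~\ref{lem:sample}, w.v.h.p.\ both seminorms of $L_j-K_i/m$ are at most $\lambda\sqrt f$. In this case $\nm{L_j}\le f$. With $h_{i+1}:=D+c_i/m$, we also obtain from~\eqref{eq:leftover} that
\[ \dn{H_j+L_j-h_{i+1}u}\le\lambda\sqrt D+\lambda\sqrt f+2\lambda\sqrt D\le4\lambda\sqrt D. \]
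So the hypotheses of Lemma~\ref{lem:cover} hold at the next level.

Let $j^*$ be the unique element of $I_\ell$, and let $F:=H_{j^*}\cup K_{\ell-1}$. This graph is $d$-regular, where $d:=N-s_{\ell-1}$. Moreover, $\nm{F-Du}\le\lambda\sqrt D+f/5\le f$. Hence $|d-D|\le f$ by~\ref{N2}. It follows that $d\in[\lambda^{31},\lambda^{33}]$ and $\nm{F-du}\le2f\le d/\lambda$.

The construction succeeds with probability at least $1/2$, and we condition on its success. The number of matchings produced at each index $j$ is not random, so we can allocate the labels $1,\dots,N-d$ to the indices in advance. Allocate the label $0$ to $j^*$. An edge $e$ can receive a label allocated to $j$ only if $j\in\{X_e,Y_e\}$. The pairs $(X_e,Y_e)$ are independent before conditioning. So by~\eqref{eq:two}, a non-empty set $T$ of edges receives prescribed labels with probability at most $2(3D/N)^{|T|}\le(\lambda^{33}/N)^{|T|}$.
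\end{proof}

\section{Graphs without near-cliques: Proof of Theorem~\ref{thm:free}}\label{sec:free}

Let $G$ be as in Theorem~\ref{thm:free}, with vertex set $V$, and let $N:=\Delta+1$. Let $\widehat G$ be the $N$-regular graph obtained by adding a half-edge at every vertex. As $G$ has no near-clique, every odd set $S$ with $|S|\ge3$ satisfies
\begin{equation}\label{eq:hatcut}
 |\delta_{\widehat G}(S)|\ge(1+2/\lambda)N.
\end{equation}
Averaging the inequality $g(v)^2\le2(g(v)\pm g(w))^2+2g(w)^2$ over the $\Delta$ neighbours $w$ of $v$ gives $g(v)^2\le(2N/\Delta)Q_\pm(u,g)\le4Q_\pm(u,g)$. Hence every edge $e$ of $\widehat G$ satisfies
\begin{equation}\label{eq:hatres}
 \langle\beta_e^\pm,g\rangle^2\le16\,Q_\pm(u,g).
\end{equation}
In particular, $\widehat G$ is robust.

\subsection{Reserving an absorber}

Let $r:=\lceil\lambda^{180}\rceil$ and $\zeta:=\lambda^{-2}$.

\begin{definition}[Absorber]
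An \emph{absorber} is a $2r$-regular spanning subgraph $R$ of $\widehat G$ whose ordinary edges form a bipartite graph, together with a set $R_1\subseteq R$ of ordinary edges and a set $Z\subseteq V$, such that
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $R$ contains the half-edge at every vertex of $Z$, and
\item\label{A2} every vertex $v$ satisfies $d_{R_1}(v)=r\pm\lambda^{92}$ and $|N_{R_1}(v)\cap Z|\ge\zeta r/2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reserve}
There is a random absorber $R$ such that $\widehat G-R$ is always robust and the set of ordinary edges of $R$ is $(8\lambda^{400}/\Delta)$-spread.
\end{lemma}

\begin{proof}
Recall that $\Delta\ge\lambda^{600}$. Applying Chernoff's bound to a random bipartition, we can fix a spanning bipartite subgraph $B$ of $G$ with all degrees $(1\pm\lambda^{-298})\Delta/2$. Let $s:=\lambda^{400}$, and make the following choices independently.
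\begin{itemize}
\item Put each edge of $B$ into $R_0$ with probability $2s/\Delta$.
\item Put each edge of $B-R_0$ into $R_1$ with probability $2r/\Delta$.
\item Put each vertex into $Z$, into $W$, or into neither, with probabilities $\zeta$, $\zeta$ and $1-2\zeta$.
\end{itemize}
W.v.h.p.\ all degrees of $R_0$ are $(1\pm\lambda^{-198})s$. Given such an $R_0$, every vertex has expected degree $(1\pm\lambda^{-198})r$ in $R_1$. So~\ref{A2} holds w.v.h.p.

Let $v\in V$ and $U:=N_{R_0}(v)$. As $U$ lies on one side of $B$, the sum $\sum_{w\in U}d_{R_1}(w)$ is, given $R_0$, a sum of independent indicators. By Chernoff's bound, w.v.h.p.
\[ \sum_{w\in U}d_{R_1}(w)=sr\pm O(\lambda^{382})\qquad\text{and}\qquad|U\cap Z|,\ |U\cap W|=\zeta s\pm O(\lambda^{202}). \]
Define $b(w):=2r-d_{R_1}(w)-\mathbf 1_Z(w)$ and $a(w):=b(w)-\mathbf 1_W(w)$. Then $0\le a\le b\le2r$, and
\[ b(U)=sr-\zeta s\pm O(\lambda^{382}),\qquad a(U)=sr-2\zeta s\pm O(\lambda^{382}). \]
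Since $\zeta s=\lambda^{398}$, we can apply Lemma~\ref{lem:factor} to $R_0$ with $\tau:=sr-3\zeta s/2\ge4r^2$. This gives $R_2\subseteq R_0$ with $a\le d_{R_2}\le b$. Let $R$ consist of $R_1\cup R_2$, the half-edges at $Z$, and the half-edges at those $w\in W$ with $d_{R_2}(w)=b(w)-1$. Then $R$ is an absorber.

Let $J\supseteq R$ consist of $R_0\cup R_1$ and the half-edges at $Z\cup W$. The edges of $\widehat G$ belong to $J$ independently, each with probability at most $2\zeta$. By Lemma~\ref{lem:sample} applied to $\widehat G$, w.v.h.p.\ $\nm R\le\nm J\le3\zeta N$. In this case, both signs and all $g$ satisfy
\[ Q_\pm(\widehat G-R,g)\ge(1-3\zeta)\,Q_\pm(\widehat G,g). \]
Together with~\eqref{eq:hatcut} and~\eqref{eq:hatres}, this shows that the $(N-2r)$-regular graph $\widehat G-R$ is robust.

Condition on all of the above events, which together have probability at least $1/2$. Before conditioning, each ordinary edge lies in $J$ independently with probability at most $4s/\Delta$. The spreadness follows.
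\end{proof}

\subsection{Absorbing the last piece}

\begin{lemma}\label{lem:absorb}
Let $R$ be an absorber, and let $F\subseteq\widehat G-R$ be spanning and $d$-regular, where $2\le d\le\lambda^{33}$. Then the ordinary edges of $F\cup R$ have a proper $(d+2r)$-edge-colouring.
\end{lemma}

\begin{proof}
We first split $F$ into matchings which meet all $R_1$-neighbourhoods evenly. Let $\pi:=1/(8d)$ and $m:=\lceil24d\lambda\rceil\le25\lambda^{34}$. We perform $m$ independent rounds. In each round, every edge of $F$ is activated independently with probability $1/(4d)$. For any given edge, the probability that it is active and meets no other active edge is at least $\pi$. Whenever this happens, we use an independent coin to decide whether to \emph{select} the edge, in such a way that every edge is selected with probability exactly $\pi$.

Let $F_t$ be the matching formed by the edges selected for the first time in round $t$, and let $X_t$ be the set of vertices that it covers. As $(1-\pi)^m\le n^{-3}$, the $F_t$ partition $F$ with probability at least $1-1/n$. Since $F$ is regular, every vertex belongs to $X_t$ with the same probability
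\[ \alpha_t:=d\pi(1-\pi)^{t-1}\le1/8. \]
Independently, partition $Z$ into $Z_1,\dots,Z_m$ by assigning each vertex to a uniformly random part.

Whether $w\in X_t$ depends only on the choices made for edges containing $w$ or an $F$-neighbour of $w$. For vertices at pairwise distance at least $4$ in $F$, these sets of edges are disjoint. We can greedily partition $N_{R_1}(v)$ into at most $2d^3$ classes of vertices at pairwise distance at least $4$. Within a class $U$, both $|U\cap X_t|$ and $|U\cap(Z_t\setminus X_t)|$ are w.v.h.p.\ within $\lambda\sqrt{|U|}$ of their means. This follows from Chernoff's bound, and is trivial if $|U|<\lambda^2$. By the Cauchy--Schwarz inequality, the errors over all classes sum to at most $\lambda\sqrt{2d^3\cdot2r}=O(\lambda^{140.5})$. Also $\zeta r/m=\Omega(\lambda^{144})$. Using~\ref{A2}, we can therefore fix an outcome in which the $F_t$ partition $F$, and all $v$ and $t$ satisfy
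\begin{equation}\label{eq:even}
 |N_{R_1}(v)\setminus X_t|=(1-\alpha_t)r\pm\lambda^{141}
 \qquad\text{and}\qquad
 |N_{R_1}(v)\cap(Z_t\setminus X_t)|\ge\lambda^{143}.
\end{equation}

For $t=1,\dots,m$ in turn, we extend $F_t$ to a perfect matching. Let $B_t$ consist of the edges of $R_1$ not used earlier. At most $m$ edges of $R_1$ have been used at any vertex. Let $b$ be the indicator function of $V\setminus X_t$, and let $a$ be that of $V\setminus(X_t\cup Z_t)$. By~\eqref{eq:even}, Lemma~\ref{lem:factor} applies to $B_t$ with $\tau:=(1-\alpha_t)r-\lambda^{142}$. It gives a matching in $B_t$ which avoids $X_t$ and covers every vertex outside $X_t\cup Z_t$. Add $F_t$ to this matching, and then add the half-edges at the vertices of $Z_t$ which are still uncovered. These half-edges lie in $R$ by~\ref{A1}, and they are unused because the sets $Z_t$ are disjoint.

We obtain $m$ edge-disjoint perfect matchings of $F\cup R$ which cover $F$. The remaining ordinary edges lie in $R$, so they form a bipartite graph. Its maximum degree is at most $d+2r-m$, and K\H{o}nig's theorem completes the colouring.
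\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Choose $R$ by Lemma~\ref{lem:reserve}. Given $R$, apply Lemma~\ref{lem:decomp} to $\widehat G-R$. This gives $N-2r-d$ perfect matchings and a $d$-regular graph $F$. Give colour $i$ to the $i$th matching, and use Lemma~\ref{lem:absorb} to colour the ordinary edges of $F\cup R$ with the other $d+2r$ colours. Discarding the half-edges leaves a proper $N$-edge-colouring $\varphi$ of $G$.

Let $q_1:=8\lambda^{400}/\Delta$ and $q_2:=\lambda^{33}/(N-2r)$. Given $R$, the colour of an edge outside $R$ determines its label in Lemma~\ref{lem:decomp}(ii). So for every $T\subseteq E(G)$ and every $\psi:T\to[N]$,
\[ \PP(\varphi|_T=\psi)\le\sum_{T'\subseteq T}\PP(T\cap R=T')\,q_2^{|T\setminus T'|}\le(q_1+q_2)^{|T|}\le(\lambda^{401}/\Delta)^{|T|}.\qedhere \]
\end{proof}

\section{Near-clique extension: Proof of Theorem~\ref{thm:extend}}\label{sec:extend}

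\subsection{Nearly complete regular graphs}

\begin{lemma}\label{lem:dense}
Let $N\ge\lambda^{40}$, and let $\Gamma$ be an $N$-regular graph, without half-edges, of even order $\nu\le(1+10/\lambda)N$. Then $\Gamma$ has a $(\lambda^{33}/N)$-spread random proper $N$-edge-colouring.
\end{lemma}

\begin{proof}
We first check that $\Gamma$ is robust. Let $S$ have odd size. Its complement also has odd size and defines the same cut, so we may assume that $|S|\le\nu/2$. Then either $|S|=1$ or $|\delta(S)|\ge|S|(N+1-|S|)\ge2N$. This proves~\ref{R1}.

Any two vertices $v,w$ have at least $N/2$ common neighbours $x$. Averaging the inequality
\[ (g(v)-g(w))^2\le2(g(v)-g(x))^2+2(g(x)-g(w))^2 \]
over these gives $(g(v)-g(w))^2\le4Q_-(u,g)$. Every vertex $v$ lies in at least $N/4$ edge-disjoint triangles $vxx'$. For each of them,
\[ 2g(v)=(g(v)+g(x))-(g(x)+g(x'))+(g(x')+g(v)). \]
Applying the Cauchy--Schwarz inequality and averaging gives $g(v)^2\le3Q_+(u,g)$. Hence $(g(v)+g(w))^2\le12Q_+(u,g)$, and~\ref{R2} holds.

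Apply Lemma~\ref{lem:decomp} to obtain $M_1,\dots,M_{N-d}$ and $F$. Let $A_\Gamma$ and $A_F$ be the adjacency matrices, and let $g$ be a unit vector orthogonal to the constants. The complement of $\Gamma$ is $(\nu-1-N)$-regular, so $|g^{\mathsf T}A_\Gamma g|\le\nu-N$. Thus $Q_-(u,g)=1\pm10/\lambda$. By Lemma~\ref{lem:decomp}(i),
\[ d-g^{\mathsf T}A_Fg=Q_-(F,g)=(d\pm d/\lambda)(1\pm10/\lambda). \]
As $\lambda^{31}\le d\le\lambda^{33}$, it follows that $|g^{\mathsf T}A_Fg|\le12d/\lambda<d^{1-1/34}$. So $F$ has a proper $d$-edge-colouring by Theorem~\ref{thm:FJ}. Use colour $i$ on $M_i$, and use the last $d$ colours on $F$. The spreadness follows from Lemma~\ref{lem:decomp}(ii).
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:extend}]
Recall that $N=\Delta+1$ and $\eps=2/\lambda$. Rename the colours so that $\varphi$ uses precisely $1,\dots,t$. By~\eqref{eq:nc}, we have $t<\eps N$. Let $N':=N-t-1$. For $i\in[t+1]$, let $X_i$ be the set of vertices of $S$ incident with an edge of colour $i$ under $\varphi$. In particular, $X_{t+1}=\varnothing$.

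\smallskip\noindent\textbf{Step 1.} \emph{Deciding where the first $t+1$ colours are missing.}

We choose disjoint sets $Y_1,\dots,Y_{t+1}\subseteq S\setminus\bigcup_iX_i$. For $i\le t$, let $|Y_i|\in\{0,1\}$ be such that $|X_i|+|Y_i|$ is odd. Write $\sigma:=\sum_{i\le t}|Y_i|$, and let
\[ |Y_{t+1}|=|S|-N'-\sigma. \]
By~\eqref{eq:nc}, this number lies between $1$ and $2\eps N+1$, so the choice is possible.

We claim that $|Y_{t+1}|$ is odd. Summing the degrees over the odd set $S$ gives $\sum_i|X_i|\equiv\Delta\pmod2$. Hence $\sigma\equiv t-\Delta\equiv N'\pmod2$, which proves the claim. Therefore $S_i:=S\setminus(X_i\cup Y_i)$ has even size for every $i\in[t+1]$.

\smallskip\noindent\textbf{Step 2.} \emph{Using the first $t+1$ colours.}

For $i=1,\dots,t+1$ in turn, we choose a perfect matching $P_i$ of $G[S_i]-\bigcup_{i'<i}P_{i'}$ and give it colour $i$. This graph has at least $(1-3\eps)N$ vertices, and each of them has at most $3\eps N$ non-neighbours. Keep each of its edges independently with probability $\lambda^2/N$. By Theorem~\ref{thm:KLS}, the kept edges contain a perfect matching with probability at least $1/2$. Condition on this event, and let $P_i$ be such a matching. Given the earlier choices, $P_i$ is $(2\lambda^2/N)$-spread.

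\smallskip\noindent\textbf{Step 3.} \emph{Using the other colours.}

Since $\varphi$ is proper, the number of edges leaving $S$ at a vertex $v$ is the number of sets $X_i$ containing $v$. So the degree of $v$ in $G[S]-\bigcup_iP_i$ is $N'$ if $v\in\bigcup_iY_i$, and $N'-1$ otherwise. Exactly $N'$ vertices are of the second kind. Join a new vertex to all of them. This gives an $N'$-regular graph of even order $|S|+1\le(1+10/\lambda)N'$. Colour it with the colours $t+2,\dots,N$ using Lemma~\ref{lem:dense}, and delete the new vertex.

The resulting colouring of $G[S]$ is proper together with $\varphi$. Each colour is used at a single stage of the construction, which is fixed in advance. Multiplying the conditional probabilities over the stages shows that the colouring is $q$-spread, where $q=\max\{2\lambda^2/N,\lambda^{33}/N'\}\le\lambda^{34}/\Delta$.
\end{proof}

\end{document}
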